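# Rado's criterion and Roth's theorem for squares in four variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $a_1x_1^2+\dots+a_4x_4^2=0$ is partition regular exactly when some non-empty set of coefficients sums to zero, and density regular exactly when all four do. In particular, every finite colouring of $\mathbb N$ has a monochromatic solution of $x^2+y^2+z^2=w^2$. Both criteria were previously known in five or more variables. We also obtain the optimal order of magnitude for the number of solutions.

## 1. Introduction

Call an equation *partition regular* if every finite colouring of $\mathbb N$ has a monochromatic solution in pairwise distinct variables. Call it *density regular* if every set of positive upper density contains such a solution. For $\sum_{i\le s}a_ix_i^2=0$ with non-zero integer coefficients, the best previous results are as follows.

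- For $s\ge5$, Browning and Prendiville [BP] proved density regularity when $\sum a_i=0$. Chow, Lindqvist and Prendiville [CLP] proved partition regularity when some non-empty set of coefficients sums to zero. Prendiville [Pr] obtained counting versions.
- For $s=4$, only special equations were known, such as those covered by Lefmann's criterion (see [CLP, §1]). That criterion applies to neither $x^2+y^2+z^2=w^2$ nor $x^2+y^2+z^2=3w^2$.
- For $s=3$, the problem contains the Erdős–Graham question on Pythagorean triples. This is known for two colours [HKM, Le], and when only two of the variables must share a colour [FKM].

We settle the case $s=4$. Fix non-zero integers $a_1,\dots,a_4$ and put
$$Q(x)=\sum_{i=1}^4a_ix_i^2,\qquad D=a_1a_2a_3a_4,\qquad Z_N=\begin{cases}N^2\log N&\text{if $D$ is a square,}\\ N^2&\text{otherwise.}\end{cases}$$
There are $O(Z_N)$ zeros of $Q$ in $[N]^4$ (see §3), so the following bounds have the optimal order.

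**Theorem 1.**

1. Suppose $\sum_{i\in I}a_i=0$ for some non-empty $I$. For each $r$ and all large $N$, every $r$-colouring of $[N]$ has $\gg_r Z_N$ monochromatic zeros of $Q$ with pairwise distinct coordinates.
2. Suppose $a_1+\dots+a_4=0$. For each $\delta>0$ and all large $N$, every $A\subset[N]$ with $|A|\ge\delta N$ contains $\gg_\delta Z_N$ such zeros.

Both hypotheses are necessary: the first by Rado's theorem, and the second by considering the class $1 \bmod q$ for large $q$. In particular, **$x^2+y^2+z^2=w^2$ is partition regular and $x^2+y^2+z^2=3w^2$ is density regular.** We do not compute the constants, and we claim nothing about three variables.

The five-variable proofs use $L^p$ restriction estimates for squares with $p>4$. These lose a logarithm at $p=4$. We replace them by an inverse theorem for
$$T_N(F_1,\dots,F_4)=\frac1{Z_N}\sum_{x\in[N]^4,\ Q(x)=0}\ \prod_{i=1}^4F_i(x_i).$$

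**Theorem 2.** For every $\varepsilon>0$ there is $\delta>0$ such that the following holds for large $N$. If $|F_i|\le1$ and $|T_N(F_1,\dots,F_4)|\ge\varepsilon$, then for each $i$ there are $\theta,\xi\in\mathbb R$ with
$$\big|\mathbb E_{x\in[N]}F_i(x)e(\theta x^2+\xi x)\big|\ge\delta.$$

**Method and credit.** Our argument has parallels with two ideas of Shalom [Sh].

- Treat a correlation with too many terms as a bilinear form, so that each half can be handled separately by the $U^3$ theory of four linear forms.
- Use positive semi-definite (PSD) doubly stochastic operators in place of conditional expectations.

Here $T_N$ is bilinear in $F_1\otimes F_2$ and $F_3\otimes F_4$. It factors through the conditional expectation onto the level sets of $a_1x_1^2+a_2x_2^2$. We dominate that expectation by a PSD doubly stochastic operator built from finitely many rational rotations. This replaces the quadratic equation by averages over four linear forms.

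The use of multiplication in a quadratic ring is modelled on the Daboussi–Kátai argument as used in [FH]. The majorant in §3 draws on Erdős's method for divisor sums, the Brun–Hooley sieve, and [GT2, Ma]. The separation of the main term into local and compact-group factors is in the spirit of [CPV].

## 2. Conventions and quoted results

Constants may depend on the $a_i$. We write $e(t)=e^{2\pi it}$ and $\hat{\mathbb Z}=\prod_p\mathbb Z_p$. As usual, $\tau$ counts divisors, $\Omega$ counts prime factors with multiplicity, and $\|t\|$ is the distance from $t$ to $\mathbb Z$. Functions on $[N]$ are extended by zero.

Fix a non-principal ultrafilter, and let $\lim$ denote the limit in $N$ along it. "Fixed" means independent of $N$. Let ${}^*\mathbb R$ be the ultrapower of $\mathbb R$, and let $X$ be the ultraproduct of the sets $[N]$ with its Loeb probability measure. A uniformly bounded sequence of functions on $[N]$ defines an element of $L^\infty(X)$. Every element arises in this way, with the same bound.

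For $k=1,2$ define the $\mathbb Q$-subspace
$$\mathfrak M_k=\{\theta\in{}^*\mathbb R:\ \|q\theta\|=O(N^{-k})\text{ for some fixed }q\ge1\}.$$
A vector in ${}^*\mathbb R^d$ is *irrational* if its coordinates are $\mathbb Q$-independent modulo $\mathfrak M_1$.

A *progression* is a set $N\mathcal I\cap(x_0+q\mathbb Z)$, where $\mathcal I\subset(0,1]$ is an interval of positive length. A *cell* of modulus $q$ is a set $N\mathcal R\cap(z_0+q\mathbb Z^2)$, where $\mathcal R$ is a non-empty bounded open convex polygon. All data other than $N$ are fixed.

We quote four results.

**(A)** [BB, Corollary 1]. Let $g(z)=a_1z_1^2+a_2z_2^2$ and $\psi(p)=\left(\frac{-a_1a_2}{p}\right)$. Uniformly over multiplicative $h$ with $0\le h\le\tau^3$,
$$\sum_{z\in[N]^2,\ g(z)\ne0}h(|g(z)|)\ll N^2\exp\sum_{p\le N,\ p\nmid 2D}\frac{(1+\psi(p))(h(p)-1)}p .$$

**(B)** The $U^3$ inverse theorem ([GT1]; [GT2, Proposition 8.4]). If $|F|\le1$ and $\|F\|_{U^3[N]}\ge\delta$, then $F$ has correlation $\gg_\delta1$ with a sequence $\phi(g^xx_0)$ on a 2-step nilmanifold. The nilmanifold belongs to a finite list depending only on $\delta$, its group is connected and simply connected, and $\phi$ has Lipschitz norm $O_\delta(1)$.

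**(C)** The generalised von Neumann inequality [GT2, §4 and Proposition 7.1]. Let $L_1,\dots,L_4$ be fixed, pairwise non-proportional rational linear forms that are integer-valued on a cell $\mathcal C$. Suppose $|f_i|\le1$, $f_1$ is supported on $[N]$, and $\lim\|f_1\|_{U^3[N]}=0$. Then $\lim\mathbb E_{z\in\mathcal C}\prod f_i(L_iz)=0$.

**(D)** Weyl's inequality on boxes (the abelian case of [GT3, Theorem 8.6], with its erratum). Let $\phi$ be a real polynomial of fixed degree $k\ge1$ in a fixed number of variables. Suppose $|\mathbb E\,e(\phi)|\ge\delta$ on $\prod[X_i]$, with all $X_i$ large in terms of $\delta$. Then some positive integer $q\ll_\delta1$ satisfies $\|q\phi_{\mathbf j}\|\ll_\delta\prod X_i^{-j_i}$ for every coefficient $\phi_{\mathbf j}$ of degree $k$.

We also use the classical theorems of Mertens and Dirichlet. Finally, we use the Dirichlet–Weber theorem: for non-square $n$, the primes of the form $x^2-ny^2$ have divergent reciprocal sum.

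## 3. A pseudorandom majorant

In §§3–5 we treat the first variable; the others follow by relabelling. Two of $a_2,a_3,a_4$ have the same sign, so we may assume $a_3a_4>0$. Put
$$g(z)=a_1z_1^2+a_2z_2^2,\qquad \iota=\begin{pmatrix}0&-a_2\\a_1&0\end{pmatrix},\qquad G=\{c+c'\iota:\ c,c'\in\mathbb Q,\ c^2+a_1a_2c'^2=1\}.$$
The abelian group $G\subset SL_2(\mathbb Q)$ preserves $g$ and acts freely on $\mathbb Q^2\setminus\{0\}$.

Call $p$ *good* if $p\nmid2D$. Let $\chi(p)=\left(\frac{-a_3a_4}{p}\right)$, a non-principal character. Define a multiplicative function $\rho$ by
$$\rho(p^l)=\sum_{i=0}^l\chi(p)^i\quad\text{for good }p,\qquad \rho(p^l)=l+1\quad\text{otherwise.}$$
Then $0\le\rho\le\tau$. Counting ideals in $\mathbb Q(\sqrt{-a_3a_4})$ shows that $|a_3x_3^2+a_4x_4^2|=n\ge1$ has $O(\rho(n))$ solutions. Since $\chi\psi(p)=\left(\frac Dp\right)$, result (A) gives
$$\sum_{z\in[N]^2,\ g(z)\ne0}\rho(|g(z)|)\ll Z_N .$$
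In particular $T_N(1,1,1,1)\ll1$.

For good $p$, the form $g$ is either equivalent over $\mathbb Z_p$ to $z_1z_2$ or anisotropic modulo $p$. So Haar-random $z\in\mathbb Z_p^2$ satisfies
$$\mathbb P(p\mid g(z))=\frac{1+\psi(p)}p+O(p^{-2}),\qquad \mathbb P(p^l\mid g(z))\le\frac{l+1}{p^l}.\tag{1}$$
At the remaining primes the second bound holds up to a constant. Hence the positive numbers
$$c_p=\int_{\mathbb Z_p^2}\rho(p^{v_p(g(z))})\,dz$$
equal $1+\chi(p)(1+\psi(p))/p+O(p^{-2})$ for good $p$. It follows that $\prod_{p\le y}c_p\ll Z_N/N^2$ for $y\le N$.

For an integer $w>2|D|$ put
$$\nu_w(z)=\prod_{p\le w}c_p^{-1}\rho(p^{v_p(g(z))})1_{p^w\nmid g(z)}.$$
This function has mean at most $1$. Its period is *$w$-smooth*, meaning that it has no prime factor above $w$.

**Proposition 3.** Fix integers $k\ge1$ and $w>2|D|$. For large $N$ there is $\nu:\mathbb Z^2\to[0,N^{1/50}]$, depending on $z$ only through $g(z)$, with the following properties.

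(a) For every $H:[N]^2\to[0,1]$,
$$\frac1{Z_N}\sum_{g(z)\ne0}\rho(|g(z)|)H(z)\le C_k\,\mathbb E_{[N]^2}\,\nu_w\nu H+O\Big(\frac1k+\frac1w\Big),$$
where $C_k$ does not depend on $w$.

(b) Let $\mathcal C$ be a cell of $w$-smooth modulus, and let $\gamma\in G$ be fixed with $w$-smooth denominator. For all 1-bounded functions $f_i$ on $\mathbb Q$,
$$\Big|\lim\mathbb E_{z\in\mathcal C}(\nu(z)-1)f_1(z_1)f_2(z_2)f_3((\gamma z)_1)f_4((\gamma z)_2)\Big|\ll w^{-1/16}.$$
The implied constant does not depend on $k$, $\gamma$ or $\mathcal C$.

*Proof.* Put $y=N^{1/(2400k)}$ and $k_j=k(j+1)^2$. For $j\ge0$, let $\mathcal P_j$ be the set of primes $p>w$ in $(y^{2^{-j-1}},y^{2^{-j}}]$. Then $\sum_{p\in\mathcal P_j}1/p\ll1$, and $O(\log\log N)$ of these blocks are non-empty. Write $n_j$ for the part of $n$ composed of primes in $\mathcal P_j$.

Define $\lambda$ by $\sum_{d\mid n}\lambda(d)=\sqrt{\rho(n)}$. It is multiplicative and $|\lambda|\le1$. With $d$ restricted to integers composed of primes in $\mathcal P_j$, set
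$$\rho_j(n)=\Big(\sum_{d\mid n,\ \Omega(d)\le k_j}\lambda(d)\Big)^2,\qquad \kappa_j=\int_{\hat{\mathbb Z}^2}\rho_j(g(z))\,dz,\qquad \nu(z)=\prod_j\frac{\rho_j(g(z))}{\kappa_j}.$$
We have $\rho_j(n)\le\tau(n_j)^2$, and $\rho_j(n)=\rho(n_j)$ whenever $\Omega(n_j)\le k_j$. Also $1_{\Omega(n_j)>k_j}\le\tau(n_j)/k_j$.

By (1), $\int\tau(g(z)_j)^3\,dz\ll1$ and $\mathbb P(g(z)_j=1)\gg1$. Therefore
$$1\ll\kappa_j\le(1+O(1/k_j))\prod_{p\in\mathcal P_j}c_p.\tag{2}$$
Since $2\sum_j2^{-j}k_j=24k$, we can expand
$$\nu(z)=\sum_{d\le N^{1/100}}\lambda'_d1_{d\mid g(z)},\qquad |\lambda'_d|\le N^{o(1)},\tag{3}$$
where $d$ has no prime factor $\le w$. In particular $\nu\le N^{1/50}$.

(a) Call $n$ *exceptional* if $\Omega(n_j)>k_j$ for some $j$, or $p^w\mid n$ for some $p\le w$. Apply (A) to $h(n)=\rho(n)\tau(n_j)$ and to $h(n)=\rho(n)(1+v_p(n))^2$. Each sum is $O(Z_N)$, uniformly in $j$ and $p$. Exceptional values of $|g(z)|$ therefore contribute $O(\sum_j1/k_j+w\cdot w^{-2})$ to the left side of (a).

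Any $n\le N^3$ has at most $7200k$ prime factors above $y$. So for non-exceptional $n=|g(z)|$, (2) gives
$$\rho(n)\le2^{7200k}\Big(\prod_{p\le w}c_p\prod_j\kappa_j\Big)\nu_w(z)\nu(z)\le C_k\frac{Z_N}{N^2}\nu_w(z)\nu(z).$$

(b) Let $q$ be the modulus of $\mathcal C$ times the denominator of $\gamma$. Let $s_1,\dots,s_4$ be the integer vectors
$$q(0,1),\quad q(1,0),\quad q\gamma^{-1}(0,1),\quad q\gamma^{-1}(1,0).$$
The factor $f_i$ is invariant under $z\mapsto z+s_i$, and $g(s_i)$ is a unit at every $p>w$.

Replace $z$ by $z+\sum h_is_i$ and average over $h_i\le N^{1/2}$. This changes the average by $o(1)$. Four applications of Cauchy–Schwarz then bound its 16th power by
$$\mathbb E_{z,h^0,h^1}\prod_{\omega\in\{0,1\}^4}(\nu(z_\omega)-1),\qquad z_\omega=z+\sum_ih_i^{\omega_i}s_i.$$
It suffices to show, for each $S\subset\{0,1\}^4$, that
$$\mathbb E\prod_{\omega\in S}\nu(z_\omega)=1+O(1/w)+o(1).\tag{4}$$

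By (3), the product has at most $N^{0.16}$ terms. Each has period at most $N^{0.16}$, coprime to $q$. With total error $N^{0.32-0.5+o(1)}$, we may therefore take $z,h^0,h^1$ to be Haar-random over $\prod_{p>w}\mathbb Z_p$. Different primes are then independent.

Let $m_p$ be the joint law of the valuations $(v_p(g(z_\omega)))_{\omega\in S}$, and let $m_p'$ be the product of its marginals. Each marginal obeys (1).

Suppose $\omega_i\ne\omega'_i$, and condition on all variables except $h_i^0,h_i^1$. Then $g(z_\omega)$ and $g(z_{\omega'})$ are quadratic polynomials in two independent variables, with unit leading coefficients. So $p$ divides both with probability at most $4/p^2$.

Give signed measures on $\mathbb Z_{\ge0}^S$ the norm
$$\|m\|=\sum_l|m(l)|\prod_\omega(l_\omega+1)^2.$$
By the last observation and (1), the part of $m_p$ or $m_p'$ on $\sum l_\omega\ge2$ has norm $O(p^{-2})$. The two measures have the same marginals, so their masses at the remaining points agree up to $O(p^{-2})$. Thus
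$$\|m_p-m'_p\|\ll p^{-2},\qquad \|m_p\|,\ \|m_p'\|\le1+O(1/p).$$
The norm is multiplicative under tensor products. Telescoping over $\mathcal P_j$ and using $\rho_j(n)\le\tau(n_j)^2$ gives
$$\mathbb E\prod_{\omega\in S}\rho_j(g(z_\omega))=\kappa_j^{|S|}+O\Big(\sum_{p\in\mathcal P_j}p^{-2}\Big).$$
Divide by $\kappa_j^{|S|}\gg1$ and multiply over $j$ to obtain (4). ∎

## 4. Domination by PSD doubly stochastic operators

Let $\mu_p$ be the measure on $\mathbb Q_p^2$ with density $c_p^{-1}\rho(p^{v_p(g(z))})1_{g(z)\in\mathbb Z_p}$. Let $\mu$ be the product of Lebesgue measure and the $\mu_p$ on the adelic plane. It is $G$-invariant and finite on compact sets. The set $\mathbf X=[0,1]^2\times\hat{\mathbb Z}^2$ has measure $1$.

**Lemma 4.** For $\mu$-almost every $z\in\mathbf X$, infinitely many $\gamma\in G$ satisfy $\gamma z\in\mathbf X$.

*Proof.* Let $\mathbf X_L$ be the set of $z\in\mathbf X$ with at most $L$ such $\gamma$. Any point is moved into $\mathbf X_L$ by at most $L$ group elements. So for every measurable $Y$,
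$$\int_{\mathbf X_L}\#\{\gamma:\gamma z\in Y\}\,d\mu=\sum_\gamma\mu(\gamma\mathbf X_L\cap Y)\le L\mu(Y).\tag{5}$$
We use this to show that $\mu(\mathbf X_L)=0$.

*Case 1: $-a_1a_2$ is not a square.* Put $q_0=4a_3a_4$, and consider the good primes $p=x^2+a_1a_2q_0^2y^2$. Their reciprocal sum diverges. Each has $\chi(p)=1$, because $p$ is a square modulo $q_0$.

The integer matrices $\pi_\pm=x\pm q_0y\iota$ have determinant $p$. The element $\gamma_p=\pi_+\pi_-^{-1}\in G$ has trace $4x^2/p-2$, so its denominator is exactly $p$. If $g$ is indefinite, multiply $\gamma_p$ by a suitable power of an integral element of $G$ given by Pell's equation. In either case the $\gamma_p$ are then distinct and bounded as real matrices.

The events $z_p\in\pi_-\mathbb Z_p^2$ are independent and have probability at least $1/(pc_p)$. Almost surely infinitely many occur. Each one that occurs puts $\gamma_pz$ in a fixed compact set $Y$. By (5), $\mu(\mathbf X_L)=0$.

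*Case 2: $-a_1a_2=b^2$.* Here $a_1g=\ell_+\ell_-$ with $\ell_\pm=a_1z_1\pm bz_2$. For each positive rational $t$, some $\gamma(t)\in G$ multiplies $\ell_\pm$ by $t^{\pm1}$.

Let $\mathcal P(z)$ be the set of good primes $p\le P$ dividing $g(z)$. The events $p\in\mathcal P(z)$ are independent, with probabilities $2(1+\chi(p))/p+O(p^{-2})$. By the inequalities of Chebyshev and Markov, with probability $1-o(1)$ as $P\to\infty$,
$$|\mathcal P(z)|\ge1.9\log\log P,\qquad \sum_{p\in\mathcal P(z)}\log p\le(\log P)^{1.1}.$$

Let $Y$ consist of the points whose finite part has $\ell_\pm\in\hat{\mathbb Z}$ and whose real part lies in $\gamma(t)[0,1]^2$ for some $|\log t|\le(\log P)^{1.1}$. Computing the area under a hyperbola gives $\mu(Y)\ll(\log P)^{1.1}$.

For $p\in\mathcal P(z)$, put $\epsilon_p=-1$ if $p\mid\ell_+(z)$ and $\epsilon_p=1$ otherwise. Every subproduct $t$ of $\prod p^{\epsilon_p}$ has $\gamma(t)z\in Y$. There are at least $(\log P)^{1.3}$ subproducts, since $1.9\log2>1.3$. So (5) gives
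$$\mu(\mathbf X_L)\le o(1)+O\big(L(\log P)^{-0.2}\big).$$
Let $P\to\infty$. ∎

Call a 1-bounded function $F$ on $[N]$ *mixing* if for every $\varepsilon>0$ there is a finite $\Gamma_0\subset G$ such that
$$\Big|\lim\mathbb E_{z\in\mathcal C}H(z)\overline{H(\gamma z)}\Big|\le\varepsilon$$
for every fixed $\gamma\notin\Gamma_0$, every cell $\mathcal C$ with $\gamma\mathcal C\subset\mathbb Z^2$, and every $H(z)=F(z_1)F'(z_2)$ with $|F'|\le1$.

**Proposition 5.**

(i) If $F_1$ is mixing and $F_2,F_3,F_4$ are 1-bounded, then $\lim T_N(F_1,\dots,F_4)=0$.

(ii) For every $\varepsilon>0$ there is $\delta>0$ such that $\lim|A|/N\le\delta$ implies $\lim T_N(1_A,1,1,1)\le\varepsilon$.

*Proof.* (i) Put $H=F_1\otimes F_2$. Let $\Pi$ be the operator that averages over the level sets of $g$ in $[N]^2$. The count $T_N$ pairs $H$ with a function of $g(z)$. That function is $O(\rho(|g(z)|))$, and it vanishes when $g(z)=0$. We may therefore replace $H$ by $\Pi H$. Proposition 3 and Cauchy–Schwarz give
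$$|\lim T_N|\ll\frac1k+\frac1w+C_k\big(\lim\mathbb E\,\nu_w\nu|\Pi H|^2\big)^{1/2}.\tag{6}$$

Fix a finite non-empty $\Gamma\subset G$. For $y\in\mathbb Q^2$ put $O(y)=\Gamma y\cap[N]^2$, and define
$$MH(z)=\mathbb E_{\gamma\in\Gamma}\ \mathbb E_{z'\in O(\gamma^{-1}z)}H(z')\qquad(z\in[N]^2).$$
Then $M$ preserves positivity, $M1=1$, and
$$\sum_zMH(z)\overline{H'(z)}=\frac1{|\Gamma|}\sum_{y:\,O(y)\ne\emptyset}\frac1{|O(y)|}\Big(\sum_{O(y)}H\Big)\overline{\Big(\sum_{O(y)}H'\Big)}.$$
So $M$ is PSD and doubly stochastic. It acts separately on each level set of $g$, and on each one $M-\Pi=(1-\Pi)M(1-\Pi)$ is PSD. Since $\nu_w\nu$ is constant on level sets,
$$\mathbb E\,\nu_w\nu|\Pi H|^2\le\mathbb E\,\nu_w\nu\,\overline H\,MH.\tag{7}$$

Write $MH(z)=\sum_{\gamma\in\Gamma\Gamma^{-1}}m_\gamma(z)H(\gamma z)$, with $m_\gamma(z)=0$ unless $\gamma z\in[N]^2$. The definition of $M$ gives
$$\sum_\gamma m_\gamma(z)=1,\qquad 0\le m_\gamma(z)\le m_1(z)=\mathbb E_{\gamma\in\Gamma}|O(\gamma^{-1}z)|^{-1}.$$

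Take $w$ large in terms of $\Gamma$. Apart from $O(N)$ points, $[N]^2$ splits into finitely many cells of $w$-smooth modulus on which $\nu_w$ and all the $m_\gamma$ are constant. The omitted points are negligible because $\nu\le N^{1/50}$. On each cell, remove $\nu$ by Proposition 3(b) and apply the mixing hypothesis. The right side of (7) then has limit at most
$$\varepsilon+O(w^{-1/16})+|\Gamma_0|\lim\mathbb E\,\nu_wm_1 .$$

Now $\nu_w$ is at most the density of $\prod_{p\le w}\mu_p$, so
$$\lim\mathbb E\,\nu_wm_1\le\int_{\mathbf X}\mathbb E_{\gamma\in\Gamma}\frac{d\mu(z)}{\#\{\gamma'\in\Gamma:\gamma'\gamma^{-1}z\in\mathbf X\}}.$$
Let $\Gamma$ run through a Følner sequence of $G$. For any finite $S\subset G$, a proportion $1-o(1)$ of the $\gamma\in\Gamma$ have $S\gamma\subset\Gamma$. By Lemma 4 and dominated convergence, the integral tends to $0$.

In (6), first let $w\to\infty$, then run through the Følner sequence, then let $\varepsilon\to0$, and finally let $k\to\infty$.

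(ii) Proposition 3 gives
$$\lim T_N(1_A,1,1,1)\ll\frac1k+\frac1w+C_k\big(w^{-1/16}+\delta\max\nu_w\big).$$
Choose $k$, then $w$, then $\delta$. ∎

## 5. The inverse theorem

Give each zero of $Q$ in $[N]^4$ mass $1/Z_N$, and let $\sigma$ be the resulting finite Loeb measure. By Proposition 5(ii), its four marginals are absolutely continuous on $X$. Hence
$$T(F_1,\dots,F_4)=\int\prod_iF_i(x_i)\,d\sigma$$
is well defined on $L^\infty(X)^4$ and equals $\lim T_N$.

A *quadratic phase* is $e(p(x))$, where $p$ has degree at most $2$ and coefficients in ${}^*\mathbb R$. Let $\mathcal Q$ be the $\sigma$-algebra on $X$ generated by the quadratic phases and the null sets. It contains all progressions.

**Theorem 6.** The value of $T$ is unchanged if any $F_i$ is replaced by $\mathbb E(F_i|\mathcal Q)$.

This implies Theorem 2. Indeed, an ultralimit of counterexamples would have $T\ne0$ but $\mathbb E(F_i|\mathcal Q)=0$ for some $i$.

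A *theta function* with matrix $B\in M_d(\mathbb Z)$ is a fixed continuous $\Psi:\mathbb R^d\to\mathbb C$ such that
$$\Psi(w+m)=e(w^TBm)\Psi(w)\qquad(m\in\mathbb Z^d).\tag{8}$$
A *theta sequence* is $e(p(x))\Psi(\alpha x+\beta)$, where $e(p(x))$ is a quadratic phase, $\alpha,\beta\in{}^*\mathbb R^d$, and $\beta=O(1)$. Call it *curved* if $|\Psi|\le1$, $\beta=0$, $\alpha$ is irrational and $B\ne B^T$. Theta sequences are bounded, and they are closed under products and conjugation.

**Lemma 7.**

(i) If a bounded $F$ is orthogonal to all theta sequences, then $\lim\|F\|_{U^3[N]}=0$.

(ii) Every theta sequence is a uniform limit on $X$ of linear combinations of functions $1_PF_0$, where $P$ is a progression and $F_0$ is either curved or a quadratic phase.

*Proof.* (i) Suppose not, and apply (B). By Arzelà–Ascoli we may take the nilmanifold and $\phi$ to be fixed. In Mal'cev coordinates the group is $\mathbb R^d\times\mathbb R^{d'}$, the lattice is $\mathbb Z^{d+d'}$, and the group law is
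$$(w,t)(w',t')=(w+w',\,t+t'+\mathbf B(w,w'))$$
with $\mathbf B$ integral and bilinear. Fejér summation in $t$ approximates $\phi$ uniformly by sums of functions $\Psi(w)e(-k\cdot t)$, where $\Psi$ obeys (8) with $B=k\cdot\mathbf B$. Along the orbit, $w=\alpha x+\beta$ with $\beta=O(1)$, and $t$ is quadratic in $x$. So $F$ correlates with a theta sequence, a contradiction.

(ii) Choose a basis of the group generated by the coordinates of $\alpha$ modulo $\mathfrak M_1$. This gives
$$\alpha=U\alpha'+n/q+O(1/N),$$
where $\alpha'$ is irrational, $U$ is a fixed integer matrix, $q$ is fixed, and $n\in{}^*\mathbb Z^d$. On a progression of modulus $q$ and diameter at most $\delta N$, we can write
$$\alpha x+\beta=U\alpha'x+w_0+m(x)+\epsilon(x).$$
Here $w_0$ is fixed, $m$ and $\epsilon$ are affine, $m(x)$ is integral, and $\epsilon(x)=O(\delta)$.

By (8), the function $|\Psi(w+\epsilon)-e(\epsilon^TBw)\Psi(w)|$ is periodic in $w$. It therefore tends to $0$ uniformly as $\epsilon\to0$. Up to a uniformly small error, our sequence on the progression is thus a quadratic phase times $\Psi'(\alpha'x)$, where
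$$\Psi'(w)=e(-w_0^TBUw)\Psi(Uw+w_0).$$
This is a theta function with matrix $B'=U^TBU$.

If $B'$ is not symmetric, we have a multiple of a curved sequence. If $B'$ is symmetric, then $e(-\frac12w^TB'w)\Psi'(w)$ has period $2$ in each coordinate. Approximating it by trigonometric polynomials gives linear combinations of quadratic phases. ∎

**Lemma 8.** Let $F$ be curved, and let $m_*$ be a non-zero entry of $B-B^T$. For fixed coprime integers $a,b$, any cell $\mathcal C$, and any 1-bounded $U,V$,
$$\Big|\lim\mathbb E_{(x,x')\in\mathcal C}F(x)\overline{F(x')}\,U(ax-bx')V(bx-ax')\Big|\le\Big(\frac{|m_*|}{\max(|a|,|b|)}\Big)^{1/4}.$$

*Proof.* By symmetry assume $b\ge|a|$. Let $q$ be the modulus of $\mathcal C$. Shift $(x,x')$ by $h(b,a)+k(a,b)$ and average over $h,k\in q[\delta N]$. The error is $O(\delta)$, and we let $\delta\to0$ at the end.

The factor $U$ does not depend on $h$, and $V$ does not depend on $k$. Two applications of Cauchy–Schwarz remove them and double $h$ and $k$. The quadratic phase cancels, because
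$$p(x+bh+ak)-p(x'+ah+bk)$$
has no $hk$ term.

Put $\Xi(\eta,\kappa)=\Psi(w+b\eta+a\kappa)\overline{\Psi(w'+a\eta+b\kappa)}$. The fourth power of the shifted average is at most the mean of
$$\Xi(\eta_0,\kappa_0)\,\overline{\Xi(\eta_0,\kappa_1)}\,\overline{\Xi(\eta_1,\kappa_0)}\,\Xi(\eta_1,\kappa_1),\tag{9}$$
evaluated at $w=\alpha x$, $w'=\alpha x'$, $\eta_i=\alpha h_i$, $\kappa_i=\alpha k_i$.

By (8), an integer shift of $\eta$ multiplies $\Xi$ by a phase independent of $\kappa$, and vice versa. An integer shift of $w$ or $w'$ multiplies $\Xi$ by a phase in $\eta$ times a phase in $\kappa$. So (9) is a continuous function on $(\mathbb R/\mathbb Z)^{6d}$. Since $\alpha$ is irrational, its mean tends to its integral.

For fixed $w,w'$, regard $\Xi$ as the kernel of an operator on $L^2([0,1)^d)$. The integral of (9) is $\operatorname{tr}((\Xi\Xi^*)^2)$. This is at most $\|\Xi\|_{\rm op}^2$, since the Hilbert–Schmidt norm is at most $1$.

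Write $\eta=(j+\eta')/b$ and $\kappa=(l+\kappa')/b$, with $j,l\in\{0,\dots,b-1\}^d$ and $\eta',\kappa'\in[0,1)^d$. By (8),
$$\Xi=e\big((w+\eta'+a\kappa)^TBj-(w'+a\eta+\kappa')^TBl\big)\,\Psi(w+\eta'+a\kappa)\,\overline{\Psi(w'+a\eta+\kappa')}.$$
For fixed $\eta',\kappa'$ this has the form
$$e\big(\tfrac ab\,l^T(B-B^T)j\big)\,u(j)\,v(l),\qquad |u|,|v|\le1.$$
Freeze all coordinates except the pair $l_r,j_s$ corresponding to the entry $m_*$. By Parseval, the kernel $e(am_*l_rj_s/b)$ has normalised operator norm $(\gcd(m_*,b)/b)^{1/2}$. Averaging over the frozen variables with Cauchy–Schwarz gives $\|\Xi\|_{\rm op}^2\le|m_*|/b$. ∎

*Proof of Theorem 6.* We first record three facts.

*A 1-bounded $F$ with $\lim\|F\|_{U^3[N]}=0$ is mixing.* The forms $z_1,z_2,(\gamma z)_1,(\gamma z)_2$ are pairwise non-proportional unless $\gamma=c+c'\iota$ has $cc'=0$. There are at most four such $\gamma$, and (C) handles all the others.

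*If $F_0$ is curved and $P$ is a progression, then $1_PF_0$ is mixing.* For $c'\ne0$, use the coordinates $x=z_1$ and $x'=(\gamma z)_1$. Then
$$z_2=\frac{cx-x'}{a_2c'},\qquad(\gamma z)_2=\frac{x-cx'}{a_2c'}.$$
The image of a cell, intersected with $P\times P$, is a finite disjoint union of cells up to $O(N)$ points. Apply Lemma 8 with $c=a/b$. Only finitely many $\gamma$ have $\max(|a|,|b|)$ below any given bound.

*Such a function $1_PF_0$ has zero conditional expectation on $\mathcal Q$.* Lemma 8 on $P\times P$, with $U=V=1$ and $b\to\infty$, shows that every curved sequence has mean zero on $P$. A curved sequence times a quadratic phase is again curved.

Now fix $F_2,F_3,F_4$. By Radon–Nikodym, $T(F,F_2,F_3,F_4)=\int F\mathcal D$ for some $\mathcal D\in L^1(X)$. Let $\mathcal N\supset\mathcal Q$ be the $\sigma$-algebra generated by the theta sequences and the null sets.

By Lemma 7(i), the first fact and Proposition 5(i), $\mathcal D$ annihilates every bounded $F$ with $\mathbb E(F|\mathcal N)=0$. So $\mathcal D$ is $\mathcal N$-measurable.

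By Lemma 7(ii), the other two facts and Proposition 5(i), $\mathcal D-\mathbb E(\mathcal D|\mathcal Q)$ annihilates every theta sequence. These span an algebra that is closed under conjugation and generates $\mathcal N$. Hence $\mathcal D=\mathbb E(\mathcal D|\mathcal Q)$. ∎

## 6. The local problem

We now drop the convention $a_3a_4>0$. Fix a non-empty $I$ with $\sum_{i\in I}a_i=0$, and let $J$ be its complement. Then $|I|\ge2$.

The indicator vector $\mathbf b_0$ of $I$ is a zero of $Q$. So $Q$ is the orthogonal sum of a hyperbolic plane containing $\mathbf b_0$ and a binary form of determinant $-D$ modulo squares. After scaling, there is a basis of $\mathbb Q^4$ consisting of integer vectors $\mathbf b_0,\dots,\mathbf b_3$ with
$$Q(s\mathbf b_0+\zeta_1\mathbf b_1+\zeta_2\mathbf b_2+t\mathbf b_3)=c_0(\zeta_1^2-D\zeta_2^2-st),\qquad c_0\ne0.$$
If $|J|=2$, we take $\mathbf b_3$ supported on $I$, and we take $\mathbf b_1,\mathbf b_2$ to be multiples of the two coordinate vectors indexed by $J$.

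Let $R=\mathbb Z[\omega]/(\omega^2-D)$, with conjugation $\omega\mapsto-\omega$ and norm $\mathrm N$. For $v=(\alpha,\beta)\in R^2\cong\mathbb Z^4$, write $\bar\alpha\beta=\zeta_1+\zeta_2\omega$ and set
$$P(v)=\mathrm N(\beta)\mathbf b_0+\zeta_1\mathbf b_1+\zeta_2\mathbf b_2+\mathrm N(\alpha)\mathbf b_3 .$$
Then $Q(P(v))=0$, and the coordinates $P_i$ are integral quadratic forms in four variables.

Over $\mathbb C$, identify $Q$ with a multiple of the determinant on $2\times2$ matrices. Then $P$ becomes the map $(\mathbf x,\mathbf y)\mapsto\mathbf x\mathbf y^T$, which is onto the cone $Q=0$. Each coordinate $x_i$ is the pairing with a non-isotropic vector. So it pulls back to $\mathbf x^TC\mathbf y$ with $C$ invertible. This proves:

- **(P1)** Each $P_i$ is non-degenerate.
- **(P2)** The $P_i$ are linearly independent, and every linear relation among the $P_i^2$ is a multiple of $\sum a_iP_i^2=0$.

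Call $v\in(\mathbb R\times\hat{\mathbb Z})^4$ *primitive* if $\alpha,\beta$ generate the unit ideal of $R/pR$ for every prime $p$. Below, "density" means relative Haar measure.

**Lemma 9.** There are $c_1\in(0,1]$ and $m_0\in\mathbb N$, depending only on $P$, with the following property. Put
$$\mathcal B_n=[0,c_1/n]\times m_0n!\,\hat{\mathbb Z}.$$
Let $E,S\subset[0,1]\times\hat{\mathbb Z}$ be Borel. Suppose $E$ has positive measure, and $S$ has density at least $\kappa>0$ in $\mathcal B_n$ for infinitely many $n$. Then for some $d\in\mathbb N$, the primitive $v$ satisfying
$$dP_i(v)\in E\quad(i\in I),\qquad dP_j(v)\in S\quad(j\in J)$$
form a set of positive measure.

*Proof.* **Linearisation.** Put $v_0=(0,1)\in R^2$. Then $P(v_0+v')=\mathbf b_0+L(v')+P(v')$, where $L$ is linear. The rational image of $L$ is the span of $\mathbf b_0,\mathbf b_1,\mathbf b_2$, namely $\{x:\sum_Ia_ix_i=0\}$.

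Let $J'$ be either $J$ or a singleton in $I$, and use subscripts for coordinate projections. Then $L_{J'}$ is surjective over $\mathbb Q$. Choose $m_0$ and integer matrices $\Sigma_{J'}$ with $L_{J'}\Sigma_{J'}=m_0\,\mathrm{Id}$. For any scalar $\delta$,
$$L_{J'}+\delta P_{J'}=L_{J'}\circ\big(\mathrm{id}+\delta m_0^{-1}\Sigma_{J'}P_{J'}\big).\tag{10}$$
Also fix $c_2>0$ with $c_2|L_i|\le\frac12$ on $[-1,1]^4$ for all $i$.

**Choice of $d$.** Approximate identities converge in $L^1$. So along a subsequence of the given $n$, the density of $E$ in
$$[x_0-1/n,\ x_0+1/n]\times(b+n!\,\hat{\mathbb Z})$$
tends to $1$ for almost every $(x_0,b)\in E$. Fix such a point with $x_0>0$ and $b_p\ne0$ for all $p$. All limits below are along this subsequence.

Put $d_0=\gcd(b,n!)$ and $W=n!/d_0$. Then $b/d_0$ is a unit modulo $W$, and each fixed integer divides $W$ for large $n$.

In the box above, and also in $\mathcal B_n$, consider the events "$\ell$ divides the finite coordinate" for primes $\ell\nmid m_0n!$. They are independent with probabilities $1/\ell$. For any event $A$, Bessel's inequality gives
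$$\sum_\ell\frac1\ell\big|\mathbb P(A\mid\ell\text{ divides})-\mathbb P(A)\big|^2\le1.$$
By Dirichlet's theorem, there is therefore a prime $\ell\equiv b/d_0\pmod W$ for which this conditioning changes the densities of both $E$ and $S$ by at most $1/n$. With $d=d_0\ell$:

- $E$ has density $1-o(1)$ in $\mathcal E=[x_0-1/n,x_0+1/n]\times d(1+W\hat{\mathbb Z})$;
- $S$ has density at least $\kappa-o(1)$ in $\mathcal S=[0,c_1/n]\times dm_0W\hat{\mathbb Z}$.

**A random point.** Take $v'$ uniform in $[-1,1]^4\times\hat{\mathbb Z}^4$, and put $\delta=c_2/(x_0n)$. Let $v$ have real part $\sqrt{x_0/d}\,(v_0+\delta v')$ and finite part $v_0+Wv'$. The real and finite parts of $dP(v)$ are
$$x_0\mathbf b_0+\frac{c_2}n(L+\delta P)(v')\qquad\text{and}\qquad d\mathbf b_0+dW(L+WP)(v').$$
Different places are independent. We examine them for large $n$.

*The real place.* The inner map in (10) tends to the identity in $C^1$. So for $i\in I$, the real part of $dP_i(v)$ lies in the interval defining $\mathcal E$ and has density $O(1)$ relative to it. The joint law of the $J$-coordinates dominates a constant multiple of the uniform law on $[0,c_1/n]^J$, provided $c_1$ is small in terms of $L$ and $c_2$. This defines $c_1$.

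*Primes $p\mid W$.* Since $m_0^2\mid W$, the inner map in (10), with $W$ in place of $\delta$, is an isometry of $\mathbb Z_p^4$. So $(L+WP)_{J'}(v')$ is uniform on $L_{J'}(\mathbb Z_p^4)$, which contains $m_0\mathbb Z_p^{J'}$. These primes together affect our density comparisons by a factor of at most $m_0^2$.

*Primes $p\nmid W$.* The least such prime tends to infinity, and $v$ is uniform on $\mathbb Z_p^4$. By (P1) and the evaluation of Gauss sums, each Fourier coefficient of conductor $p^l$ of the law of $P_i(v)$ has modulus $p^{-2l}$. Its density $f_{i,p}$ therefore satisfies
$$\|f_{i,p}-1\|_2^2\ll p^{-3}.\tag{11}$$
Hence $\prod_{p\nmid W}f_{i,p}=1+o(1)$ in $L^2$.

Combining the places, for $i\in I$ the law of $dP_i(v)$ has a density on $\mathcal E$ with $L^2$ norm $O(1)$. So $dP_i(v)\in E$ with probability $1-o(1)$. Also $v$ is primitive with probability at least $1-\sum_{p\nmid W}2p^{-2}=1-o(1)$.

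It remains to bound below, independently of $n$, the probability that $dP_j(v)\in S$ for all $j\in J$.

**The $J$-coordinates.** For $x\in\prod_{p\nmid W}\mathbb Z_p$, let $h(x)$ be the density of $S$ in the fibre of $\mathcal S$ over $dx$. Then $\int h\ge\kappa-o(1)$. By the analysis of the real place and the primes dividing $W$, the probability in question is $\gg\mathbb E\prod_Jh(P_j(v))$. It suffices to prove
$$\mathbb E\prod_{j\in J}h(P_j(v))=\Big(\int h\Big)^{|J|}+o(1).\tag{12}$$
For $|J|\le1$ this follows from (11).

For $|J|=2$ and $p\nmid W$, the two coordinates are unit multiples of the coordinates of $\bar\alpha\beta$. The ring $R\otimes\mathbb Z_p$ is $\mathbb Z_p\times\mathbb Z_p$ or the unramified quadratic extension ring. In a compact discrete valuation ring with residue field of size $q$, the product of two independent uniform elements has density $(1-1/q)(l+1)$ at valuation $l$. So the joint density $f_p$ of the two coordinates satisfies $\|f_p-1\|_2^2\ll1/p$.

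Let $K_p$ be the operator on $L^2(\mathbb Z_p)$ with kernel $f_p$. Decompose this space into constants and mean-zero functions. Then:

- the block on the constants is $1$;
- the off-diagonal blocks have norm $O(p^{-3/2})$, by (11);
- the remaining block has norm $O(p^{-1/2})$.

Deleting the off-diagonal blocks changes any finite tensor product $\bigotimes K_p$ by $O(\sum_{p\nmid W}p^{-3/2})=o(1)$ in norm. The resulting product is within $O(\max_{p\nmid W}p^{-1/2})=o(1)$ of the projection onto constants.

This proves (12), uniformly, when $h$ depends on finitely many primes. The general case follows by $L^2$ approximation and (11). ∎

## 7. Proof of Theorem 1

### Step 1: reduction

There are $o(Z_N)$ zeros with two equal coordinates. To see this, suppose $x_1=x_2$.

- If $a_1+a_2\ne0$, each $x_1$ allows $N^{o(1)}$ pairs $(x_3,x_4)$, by the divisor bound for binary forms.
- If $a_1+a_2=0$, there are $O(N^2)$ such zeros. There are none unless $-a_3a_4$ is a square, and in that case $Z_N=N^2\log N$.

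Take an ultralimit of supposed counterexamples. It suffices to show that $T(1_A,1_A,1_A,1_A)>0$ for some colour class $A\subset X$ in part 1, and for the given set $A$ in part 2. In part 2 we take $I=\{1,2,3,4\}$.

### Step 2: a compact model

Choose a $\mathbb Q$-linear complement of $\mathfrak M_k$ in ${}^*\mathbb R$ for $k=1,2$. For countable subspaces $V_1,V_2$ of these complements, let $Y$ and $K$ be their compact dual groups. Define
$$u(x)=(\lim x/N,\ x)\in[0,1]\times\hat{\mathbb Z},$$
and let $y(x)\in Y$ and $t(x)\in K$ be the characters
$$y(x):\xi\mapsto\lim e(\xi x),\qquad t(x):\theta\mapsto\lim e(\theta x^2).$$
By (D), the triple $(u,y,t)$ is uniformly distributed.

Phases with $\xi\in\mathfrak M_1$ and $\theta\in\mathfrak M_2$ are functions of $u$. Each $\mathcal Q$-measurable function depends on only countably many phases. So we may choose $V_1,V_2$ such that, for each of the finitely many sets $A$ in question,
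$$\mathbb E(1_A|\mathcal Q)=\tilde\Phi_A(u,y,t)$$
with $\tilde\Phi_A$ Borel and $[0,1]$-valued. Put $\Phi_A(u,t)=\int\tilde\Phi_A\,dy$.

Let $K^\circ=\{t\in K^4:\sum a_it_i=0\}$ with its Haar probability measure, and define
$$\Lambda_A(u_1,\dots,u_4)=\int_{K^\circ}\prod_i\Phi_A(u_i,t_i)\,dt.$$

### Step 3: a lower bound from the parametrisation

Fix $d\in\mathbb N$ and a compact box $\mathcal O\subset(R\otimes\mathbb R)^2$ of positive volume, on which $\mathrm N\alpha\,\mathrm N\beta\ne0$ and $0<dP_i<1$. If $D$ is a square, we use the coordinates given by the two homomorphisms $R\to\mathbb Z$, so that $R\otimes\mathbb R=\mathbb R\times\mathbb R$. We claim that
$$T(1_A,1_A,1_A,1_A)\gg_{d,\mathcal O}\int_{\mathcal O\times\hat{\mathbb Z}^4}1_{v\text{ primitive}}\ \Lambda_A(dP(v))\,dv.\tag{13}$$

If $D$ is a square, put $\varpi=(2,\frac12)$ and let $0\le j\le\frac14\log_2N$. Otherwise put $\varpi=1$ and $j=0$. Let $\mathcal V$ be the set of pairs $(j,v)$ with $v\in R^2\cap\sqrt N\varpi^j\mathcal O$. Then $|\mathcal V|\asymp Z_N$. Since $\mathrm N\varpi=1$, each $x=dP(v)$ is a zero of $Q$ in $[N]^4$.

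On the ultraproduct of $\mathcal V$, with its Loeb probability measure, define
$$\tilde v=(\lim\varpi^{-j}v/\sqrt N,\ v)\in\mathcal O\times\hat{\mathbb Z}^4.$$
Then $u(x_i)=dP_i(\tilde v)$.

*Bounded multiplicity.* Suppose $\alpha R+\beta R=R$ and $P(v')=P(v)$. Then $\eta=\beta'/\beta$ has norm one and $v'=\eta v$, so $\eta\in R$. If $D$ is a square, $R$ has finitely many units. Otherwise $\eta$ lies in a fixed compact set. Each $v$ also occurs for only $O(1)$ values of $j$. So $(j,v)\mapsto dP(v)$ is $O(1)$-to-one on the pairs with $\alpha R+\beta R=R$.

*Primitivity.* Let $\mathfrak p$ be a maximal ideal above $p$. For each $j$, at most $O(N/p)$ of the possible values of $\alpha$ lie in $\mathfrak p$, and likewise for $\beta$.

- For non-square $D$, this holds because non-zero elements of $\mathfrak p$ have length $\gg\sqrt p$.
- For square $D$, it holds because one specified coordinate must be a non-zero multiple of $p$.

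So the proportion of $\mathcal V$ with $\alpha,\beta\in\mathfrak p$ for some $p>w$ is $O(1/w)$. Hence, outside a null set, $\alpha R+\beta R=R$ holds exactly when $\tilde v$ is primitive.

*Equidistribution.* We show that $(\tilde v,(y(x_i))_i,(t(x_i))_i)$ is uniform on $(\mathcal O\times\hat{\mathbb Z}^4)\times Y^4\times K^\circ$. A character of $Y^4\times K^\circ$ gives the phase
$$\sum_i\theta_id^2P_i(v)^2+\sum_i\xi_idP_i(v),\qquad\theta_i\in V_2,\ \xi_i\in V_1.$$
If the character is non-trivial, (P2) shows that this polynomial is non-zero. Let its degree be $2k$. Then some coefficient of that degree lies in $V_k\setminus\{0\}$, and hence outside $\mathfrak M_k$.

Every monomial of $P_i$ has scale $N$ on $\sqrt N\varpi^j\mathcal O$. For square $D$, this is because it contains one coordinate from each homomorphism. All sides of the box are $\gg N^{1/4}$. By (D), the exponential of the phase has limiting mean zero on each fixed sub-box and residue class, uniformly in $j$. This proves the equidistribution.

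By Theorem 6, we may replace each $1_A$ by the non-negative function $\tilde\Phi_A(u,y,t)$. Now discard all zeros except those of the form $dP(v)$ with $\alpha R+\beta R=R$. The three facts above give (13).

### Step 4: choice of colour

Let $U_1\supset U_2\supset\cdots$ be a basis of open neighbourhoods of $0$ in $K$, and put
$$S_{A,n}=\Big\{u:\int_{U_n}\Phi_A(u,t)\,dt>0\Big\}.$$
These sets decrease with $n$.

In part 1, the functions $\Phi_A$ sum to $1$ almost everywhere. So some colour $A$ has $S_{A,n}$ of density at least $1/r$ in $\mathcal B_n$ for infinitely many $n$. For this colour, $\int\Phi_A>0$, and every $S_{A,n_0}$ satisfies the hypothesis on $S$ in Lemma 9.

In part 2, we have $\int\Phi_A\ge\delta$ and $J=\emptyset$.

### Step 5: positivity

The space $L^1(K)$ is separable. So the map $u\mapsto\Phi_A(u,\cdot)$ has a non-zero element $\phi$ in its essential range, with $0\le\phi\le1$.

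For $s\in K$ and $[0,1]$-valued functions $(\phi_i)_{i\in I}$, let $\Lambda'(s;(\phi_i))$ be the average of $\prod_I\phi_i(t_i)$ over the coset $\sum_Ia_it_i=s$. Multiplication by $a_i$ is an automorphism of $K$, and $|I|\ge2$, so each $t_i$ is uniform on this coset. Hence $\Lambda'$ is 1-Lipschitz in each $\phi_i$ for the $L^1$ norm, and it is continuous in $s$.

Because $\sum_Ia_i=0$, the subgroup $\sum_Ia_it_i=0$ contains the diagonal. Thus $\Lambda'(0;\phi,\dots,\phi)$ is the average, over $h$ in this subgroup, of
$$\int_K\prod_{i\in I}\phi(t+h_i)\,dt.$$
This function of $h$ is continuous, non-negative, and positive at $h=0$. So $\Lambda'(0;\phi,\dots,\phi)>0$.

There are therefore $\varepsilon>0$ and a neighbourhood $U$ of $0$ such that $\Lambda'(s;(\phi_i))>0$ whenever $s\in U$ and all $\|\phi_i-\phi\|_1<\varepsilon$. Put
$$E=\{u:\|\Phi_A(u,\cdot)-\phi\|_1<\varepsilon\},$$
which has positive measure. In part 1, choose $n_0$ so that $-\sum_Ja_jt_j\in U$ whenever all $t_j\in U_{n_0}$, and put $S=S_{A,n_0}$. In part 2, let $S$ be the whole space.

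If $u_i\in E$ for $i\in I$ and $u_j\in S$ for $j\in J$, then
$$\Lambda_A(u_1,\dots,u_4)=\int_{K^J}\Lambda'\Big(-\sum_Ja_jt_j;\ (\Phi_A(u_i,\cdot))_{i\in I}\Big)\prod_{j\in J}\Phi_A(u_j,t_j)\,dt_J>0 .$$

By Lemma 9, for some $d$ the point $u=dP(v)$ satisfies these conditions for a positive-measure set of primitive $v$. Up to a null set, countably many boxes $\mathcal O$ as in Step 3 cover the real parts of these $v$. For one of them, the right side of (13) is positive. Hence $T(1_A,1_A,1_A,1_A)>0$, which proves Theorem 1. ∎
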